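\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\z{\mathbb{Z}}
\def\c{\mathbb{C}}
\def\I{\mathrm{i}}
\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Hamiltonian stable surfaces in $\s^2\times\s^2$]{Hamiltonian stable minimal Lagrangian surfaces in $\s^2\times\s^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the totally geodesic sphere and torus are the only orientable Hamiltonian stable minimal Lagrangian compact surfaces of $\s^2\times\s^2$, with no restriction on the genus. We also show that this rigidity fails without orientability, by constructing non-orientable Hamiltonian stable examples with arbitrarily negative Euler characteristic.
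\end{abstract}

\maketitle

\section{Introduction}

Minimal Lagrangian submanifolds of positively curved Einstein-K\"ahler manifolds are seldom stable, and Oh [O] proposed to test their area only against Hamiltonian deformations. The resulting notion is spectral. In the product $\s^2\times\s^2$ of two unit spheres, a minimal Lagrangian compact surface is {\em Hamiltonian stable} exactly when the first positive eigenvalue of its Laplacian is $1$, that is, when it is immersed in $\s^5(\sqrt2)$ by first eigenfunctions.

Castro and Urbano [CU] exhibited three such surfaces: the totally geodesic sphere ${\bf M}_0=\{(x,-x)\}$, the product ${\bf T}$ of two great circles, and a Klein bottle ${\bf B}$ which carries the extremal metric of [JNP] and [EGJ]. They proved in [CU, Theorem 4] that there are no others among orientable surfaces of genus $g\leq 2$ and non-orientable surfaces of Euler characteristic $\chi\geq0$. Their argument in genus two uses an area estimate which deteriorates with the genus, and a similar restriction appears in the complex projective plane [U]. Later work includes [TU], on ordinary stability, and [Z], on domains of equivariant surfaces. To our knowledge the range of topologies in [CU] has not been enlarged.

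It is natural to ask whether ${\bf M}_0$, ${\bf T}$ and ${\bf B}$ are the only examples of any topology. We answer this question, and the answer depends on orientability (Theorems \ref{Th:or} and \ref{Th:nonor}):
\begin{quote}
{\em The sphere ${\bf M}_0$ and the torus ${\bf T}$ are the only Hamiltonian stable minimal Lagrangian compact orientable surfaces of $\s^2\times\s^2$, whatever the genus.}
\end{quote}
\begin{quote}
{\em There is a sequence of Hamiltonian stable minimal Lagrangian compact non-orientable surfaces immersed in $\s^2\times\s^2$ whose Euler characteristics tend to $-\infty$ and whose images become dense.}
\end{quote}
We do not determine which negative Euler characteristics occur, nor whether there are embedded non-orientable examples other than ${\bf B}$.

In section 2 we lift Lagrangian surfaces to the manifold of orthonormal pairs of $\r^4$. The lift of a minimal one is defined up to a cyclic group of order four, and up to sign if the surface is orientable. In section 3 we prove the first result. The test functions are those with which do Carmo, Ritor\'e and Ros [DRR] classified the two-sided minimal hypersurfaces of index one in real projective space. Their theorem does not apply directly, since our surfaces correspond to {\em branched} surfaces of $\r P^3$, but we show that their argument can be carried out on the lift.

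Sections 4 and 5 are devoted to the second result. We join a large number of totally geodesic spheres by Lagrangian catenoids. Small necks normally create small eigenvalues. Here each sphere carries so many necks that the low spectrum is governed by a subelliptic operator on the space of lifts, which we can diagonalize. Gluing with these necks [La] is a known technique; see [J], [Bu], and [HK] for another construction of special Legendrian surfaces of high genus. The use of Green functions with balancing and matching conditions follows Kapouleas [K], and the collective effect of many small holes goes back to [RT]. The spheres are chosen at random, in the spirit of the abelian Cayley graphs of [AR].

\section{Legendrian lifts of Lagrangian surfaces}

We identify $\s^2\times\s^2$ with the Grassmannian of oriented planes of $\r^4$ (see [CU, section 2]). Let
\[
V=\{X=(\Psi,N)\in\s^3\times\s^3\,/\,\langle\Psi,N\rangle=0\},
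\]
and let $\pi:V\to\s^2\times\s^2$ send $X$ to the oriented plane $P=\Psi\wedge N$. This is a circle bundle, with action and connection form
\[
R_t(\Psi,N)=(\cos t\,\Psi-\sin t\,N,\ \sin t\,\Psi+\cos t\,N),\qquad \alpha=\langle dN,\Psi\rangle .
\]
The horizontal space at $X$ is $P^\perp\oplus P^\perp\equiv P^\perp\otimes\c$. Multiplication by $\I$ induces the complex structure $J$, and the Euclidean metric induces {\em one half} of the product metric. {\em From now on we use this halved metric}, for which $d\alpha=\langle J\cdot,\cdot\rangle$. Eigenvalues are doubled, so a minimal Lagrangian compact connected surface is Hamiltonian stable if and only if
\begin{equation}\label{Q}
Q(f):=\int_\Sigma\left(|\nabla f|^2-2f^2\right)\geq0\quad\hbox{whenever}\quad\int_\Sigma f=0 .
\end{equation}
For $A\in\mathfrak{so}(4)$, the function $\mu_A=\langle AN,\Psi\rangle$ is a Hamiltonian of the Killing field defined by $A$. These functions are the linear coordinates of $\s^2\times\s^2\subset\r^6$, and they satisfy $\Delta\mu_A+2\mu_A=0$ on every minimal Lagrangian surface [CU, section 5].

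We put
\[
\tau=R_{-\pi/2}:(\Psi,N)\mapsto(N,-\Psi),\qquad W=V/\langle\tau\rangle .
\]
An immersion $X$ of a surface in $V$ or $W$ is {\em Legendrian} if $X^*\alpha=0$. Then $\Phi=\pi\circ X$ is a Lagrangian immersion with metric $|d\Psi|^2+|dN|^2$. Locally every Lagrangian immersion has such a lift, unique up to a constant rotation $R_t$.

Along a horizontal curve, the covariant derivative of the base is the ordinary derivative followed by projection onto $P^\perp$. Hence the complex determinant $\Omega$ of $P^\perp\otimes\c$ is parallel along horizontal curves. Also $R_t^*\Omega=e^{2\I t}\Omega$. The {\em angle} $\theta\in\r/\pi\z$ of a Legendrian immersion in $V$ or $W$ is defined by $\Omega(dX(e_1),dX(e_2))=\pm e^{\I\theta}$, where $\{e_1,e_2\}$ is orthonormal. As in [HL] (see [P] for Gauss maps), the mean curvature vector of $\Phi$ is a fixed nonzero multiple of $J\nabla\theta$. If one of the maps $\Psi,N$ is an immersion in $\s^3$, the other one is its unit normal. If $S$ is the shape operator, expanding $\det(\I-S)$ gives
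\begin{equation}\label{angle}
\tan\theta=\pm\frac{\tr S}{1-\det S}.
\end{equation}

\begin{proposition}\label{Prop:lift}
Let $\Phi:\Sigma\to\s^2\times\s^2$ be a minimal Lagrangian immersion of an oriented surface. Then $\Phi$ has a Legendrian lift $\pm(\Psi,N):\Sigma\to V/\{\pm1\}$ such that $d\Psi,dN:T\Sigma\to P^\perp$ are weakly conformal and, for a function $c:\Sigma\to[-1,1]$,
\begin{gather*}
|d\Psi|^2=1+c,\qquad|dN|^2=1-c,\qquad\langle d\Psi,dN\rangle=0,\\
\Delta\Psi=-(1+c)\Psi,\qquad\Delta N=-(1-c)N .
\end{gather*}
\end{proposition}
\begin{proof}
A local lift has constant angle. After a rotation $R_t$ we can assume that $X^*\Omega$ is the area form, and this determines $X$ up to sign. In oriented orthonormal frames the matrix of $d\Psi+\I\,dN$ then belongs to $\mathrm{SU}(2)$. Its real and imaginary parts have the forms
$\left(\begin{smallmatrix}x&-y\\ y&x\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}x'&y'\\ y'&-x'\end{smallmatrix}\right)$,
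which gives the conformality and the first line. The $P^\perp$-components of $\Delta\Psi$ and $\Delta N$ vanish by minimality. The other components follow from $\langle\Delta\Psi,\Psi\rangle=-|d\Psi|^2$, $\langle\Delta N,N\rangle=-|dN|^2$ and $\langle\Delta\Psi,N\rangle=\langle\Delta N,\Psi\rangle=-\langle d\Psi,dN\rangle$.
\end{proof}

For $a\in\s^3$ let $S_a=\s^3\cap a^\perp$. The unit spheres $\{a\}\times S_a$ are Legendrian with angle zero, and they project onto surfaces congruent to ${\bf M}_0$. We write $\nabla_N$ for the gradient along these spheres, and
\[
\mathcal K=\hbox{span}\,\{1,\ \mu_A\,/\,A\in\mathfrak{so}(4)\}.
\]
The next inequality is the source of the non-orientable examples.

\begin{proposition}\label{Prop:limit}
If $F\in L^2(V)$ is orthogonal to $\mathcal K$ and $F\circ\tau=F$, then
$\int_V|\nabla_NF|^2\geq4\int_V|F|^2$.
\end{proposition}
\begin{proof}
Write $V=\mathrm{SO}(4)/\mathrm{SO}(2)$, using frames $(\Psi,N,e_3,e_4)$, and let $E_{ij}$ be the left invariant field which rotates the $i$-th and $j$-th vectors. Then $E_{34}F=0$, $E_{12}$ generates $R_t$, and $|\nabla_NF|^2=|E_{23}F|^2+|E_{24}F|^2$. Since $F\circ\tau=F$, the integral $2\int|\nabla_NF|^2$ is the quadratic form of
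\[
-(E_{13}^2+E_{14}^2+E_{23}^2+E_{24}^2)=-\sum_{i<j}E_{ij}^2+E_{12}^2+E_{34}^2 .
\]
We use the Peter-Weyl decomposition. On vectors of weight $(w,0)$ in the representation of highest weight $(l_1,l_2)$ this operator equals $l_1(l_1+2)+l_2^2-w^2$. Here $|w|\leq l_1$, and invariance under $\tau$ means that $w\in4\z$. If $l_1\leq1$, then $w=0$, the representation is trivial or $\Lambda^2_\pm\r^4$, and we get the space $\mathcal K$. If $l_1\geq2$ and $w=0$, the eigenvalue is at least $8$. If $|w|\geq4$, it is at least $2|w|\geq8$.
\end{proof}

\section{Orientable surfaces}

\begin{theorem}\label{Th:or}
Let $\Phi:\Sigma\to\s^2\times\s^2$ be a Hamiltonian stable minimal Lagrangian immersion of a compact connected orientable surface. Then $\Phi$ is an embedding and $\Phi(\Sigma)$ is congruent to ${\bf M}_0$ or to ${\bf T}$.
\end{theorem}
\begin{proof}
By [CU, Theorem 4(2)] it is enough to prove that $\Sigma$ is a sphere or a torus. We use the lift of Proposition \ref{Prop:lift}, and write $\Psi_a=\langle\Psi,a\rangle$ and $N_a=\langle N,a\rangle$ for $a\in\r^4$. If $|c|\equiv1$, one of the maps $\Psi,N$ is locally constant and the other one is a local isometry to a unit sphere, so $\Sigma$ is a sphere. Suppose from now on that $|c|<1$ on a non-empty open set.

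If $u,v$ are linear combinations of the functions $\Psi_a,N_a$, then $F=u\Psi+vN$ does not depend on the sign of the lift, and so it is a map $\Sigma\to\r^4$. We apply $Q$ to it componentwise. By Proposition \ref{Prop:lift},
\begin{gather*}
Q(F)=Q_1(u)+Q_2(v),\\
Q_1(u)=\int_\Sigma\left(|\nabla u|^2-(1-c)u^2\right),\qquad Q_2(v)=\int_\Sigma\left(|\nabla v|^2-(1+c)v^2\right),
\end{gather*}
and
\begin{equation}\label{LF}
\begin{split}
\Delta F+2F={}&(\Delta u+(1-c)u)\Psi+(\Delta v+(1+c)v)N\\
&+2\,d\Psi(\nabla u)+2\,dN(\nabla v).
\end{split}
\end{equation}
The functions $\Psi_b$ lie in the kernel of $Q_2$. By (\ref{Q}), if $\int F=0$ then $Q(F)\geq0$, with equality only when $\Delta F+2F=0$.

We claim that the linear map $b\mapsto\int_\Sigma\Psi_bN$ is injective. Let $b$ be in its kernel. Then $F=\Psi_bN$ has mean zero and $Q(F)=0$, so (\ref{LF}) gives $dN(\nabla\Psi_b)=0$. Where $|c|<1$, both $d\Psi$ and $dN$ are isomorphisms onto $P^\perp$, and hence $b=\Psi_b\Psi+N_bN$ on this open set. Differentiating, $\Psi_b\,d\Psi+N_b\,dN=0$. Taking norms, $(1+c)\Psi_b^2+(1-c)N_b^2=0$. Thus $b=0$.

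Therefore for each $a\in\r^4$ there is $b\in\r^4$ such that
\[
F_a=\Psi_a\Psi+(N_a+\Psi_b)N
\]
has mean zero. We have
\[
0\leq Q(F_a)=Q_1(\Psi_a)+Q_2(N_a)=2\int_\Sigma c\,(\Psi_a^2-N_a^2).
\]
The sum of the right hand sides over an orthonormal basis of $\r^4$ is zero. So $\Delta F_a+2F_a=0$ for each vector $a$ of the basis, and the $\Psi$-component of (\ref{LF}) gives $c\,\Psi_a=0$. Hence $c\equiv0$. Now $\Psi$ is locally a homothetic immersion in $\s^3$ with principal curvatures $\pm1$. By the Gauss equation $\Sigma$ is flat, and so it is a torus.
\end{proof}

\begin{corollary}
A minimal Lagrangian compact connected surface of $\s^2\times\s^2$ other than ${\bf M}_0$ and ${\bf T}$ has Morse index at least $2g+2$ if it is orientable of genus $g$, and at least $2-\chi$ if it is non-orientable.
\end{corollary}
\begin{proof}
Let $\Ind_0$ count the eigenvalues in $(0,2)$. By [CU, section 5], the index is $2g+2\Ind_0(\Sigma)$ in the first case. In the second it is $1-\chi+\Ind_0(\tilde\Sigma)$, where $\tilde\Sigma$ is the orientable double cover, whose immersion is not injective. Theorem \ref{Th:or} gives $\Ind_0\geq1$ in both cases.
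\end{proof}

\section{Configurations of totally geodesic spheres}

In the rest of the paper $k$ is a large integer and
\[
\e=\exp(-k^{1/4}),\qquad n=\lceil\e^{-2}\rceil .
\]
Constants $C$ are independent of $k$, and $o(1)$ refers to $k\to\infty$. We write $x\lesssim y$ when $x\leq k^Cy$. Thus $0\leq x\lesssim\e^\delta$ with $\delta>0$ implies $x=o(1)$.

We regard $\r^4$ as the quaternions, with $\c$ acting on the left. Let $(a,b)$ be the Hermitian product, whose real part is $\langle a,b\rangle$. For $a,b\in\s^3$ with $(a,b)\neq0$ we define
\[
\nu(a,b)=|(a,b)|,\qquad t(a,b)=\arg(a,b)-\pi/2,\qquad p(a,b)=e^{\I t(a,b)}b\in S_a .
\]
Then, with $t=t(a,b)\in\r/2\pi\z$,
\begin{equation}\label{meet}
t(b,a)=\pi-t,\qquad e^{\I t}\,(b,p(b,a))=\tau(a,p(a,b)).
\end{equation}
So the spheres over $a$ and $e^{\I t}b$ meet in $W$, at the points $(a,\pm p(a,b))$. The derivatives of $t$ and $p$ are bounded by powers of $1/\nu$. For fixed $a$, the pair $(t,p)$ ranges over the product of the circle and the hemisphere $\{\langle a,\I p\rangle>0\}$ of $S_a$, and the volume element of $b=e^{-\I t}p$ is
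\begin{equation}\label{density}
\langle a,\I p\rangle\,dp\,dt .
\end{equation}

We shall use the odd function $G(z)=\frac z2\log(1-z^2)$. For $q\in\s^2$ a direct computation gives
\begin{equation}\label{Green}
(\Delta+2)\,G(\langle\cdot,q\rangle)=-3\langle\cdot,q\rangle\quad\hbox{on }\s^2\setminus\{\pm q\}.
\end{equation}

\begin{proposition}\label{Prop:conf}
For every large $k$ there are points $a_1,\dots,a_k\in\s^3$ and, for $i\neq j$, real numbers $\e_{ij}=-\e_{ji}$ and angles $t_{ij}\in\frac\pi n\z$ with $t_{ji}=\pi-t_{ij}$ modulo $2\pi$, with the following properties. Define $q_{ij}\in S_{a_i}$, $|\sigma_{ij}|<\pi/2$ and $c_{ij}$ by
\[
e^{\I t_{ij}}a_j=\sin\sigma_{ij}\,a_i+\cos\sigma_{ij}\,q_{ij},\qquad c_{ij}=\sum_{l\neq i,j}\e_{il}\,G(\langle q_{ij},q_{il}\rangle).
\]
\begin{enumerate}
\item $\e\lesssim|\e_{ij}|\lesssim\e$ and $|\sigma_{ij}|+|t_{ij}-t(a_i,a_j)|+|q_{ij}-p(a_i,a_j)|\lesssim\e$.
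\item For each $i$, the points $\pm q_{ij}$ are at distance at least $k^{-2}/2$ from each other, and a disc of radius $k^{-1/4}$ of $S_{a_i}$ contains at most $C\sqrt k$ of them.
\item The balancing and matching conditions hold approximately:
\[
\Big|\sum_j\e_{ij}q_{ij}\Big|\lesssim\e^{5/3},\qquad
\big|\sigma_{ij}-(\e_{ij}\log|\e_{ij}|-\e_{ij}+c_{ij}-c_{ji})\big|\lesssim\e^{6/5}.
\]
\item The measures $\frac1k\sum_i\delta_{a_i}$ converge weakly to the uniform probability on $\s^3$.
\item Let $M_m$ be the Hermitian $k\times k$ matrix with zero diagonal and entries $k^{-1}e^{2\I mt_{ij}}$. Its operator norm tends to zero as $k\to\infty$ and $|m|\to\infty$ with $m\in\z$, $|m|\leq n/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We take independent random variables, each uniformly distributed: $a_i^0$ in $\s^3$, $\xi_i$ in the cube $[-1,1]^3$ of imaginary quaternions, and $U_{ij}$ ($i<j$) in $\{1,\dots,n'\}$, where $n'=\lceil\e^{-4/5}\rceil$. Put
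\[
a_i=\exp(\e^{2/3}\xi_i)\,a_i^0 .
\]
The $a_i$ are also independent and uniform. Write $\nu^0_{ij}=\nu(a_i^0,a_j^0)$ and $p^0_{ij}=p(a_i^0,a_j^0)$.

{\em Step 1: the points $a_i^0$.} The circle valued function
\[
\Theta(b_1,b_2,b_3,b_4)=t(b_1,b_2)+t(b_2,b_3)+t(b_3,b_4)+t(b_4,b_1)
\]
is the argument of $(b_1,b_2)(b_2,b_3)(b_3,b_4)(b_4,b_1)$. It is real analytic and non-constant on a connected open set of full measure, so $\nabla\Theta\neq0$ almost everywhere. Its law is then absolutely continuous, and $\eta_m=|\mathbb E\,e^{2\I m\Theta}|$ tends to $0$ as $|m|\to\infty$ by the Riemann-Lebesgue lemma.

With probability $1-o(1)$ the following hold.
\begin{enumerate}
\item[(a)] $\nu^0_{ij}\geq k^{-2}$, and for each $i$ the points $\pm p^0_{ij}$ are $k^{-2}$-separated.
\item[(b)] Each disc of radius $2k^{-1/4}$ of $S_{a_i^0}$ contains at most $C\sqrt k$ of these points.
\item[(c)] $\frac1k\sum\delta_{a_i^0}$ is within $o(1)$ of the uniform measure in the Prokhorov distance.
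\item[(d)] $|\nabla\Theta|\geq1/k$ at all but $o(k^4)$ of the quadruples of points $a_i^0$.
\end{enumerate}
Indeed, given $a_i^0$, the $p^0_{ij}$ are independent with bounded density by (\ref{density}). Each of the $O(k^3)$ events excluded in (a) has probability $O(k^{-4})$. Property (b) follows from Chernoff's bound on a net of $O(k)$ slightly larger discs, (c) from the law of large numbers, and (d) from Markov's inequality.

We recall McDiarmid's inequality [M]: if a function $Z$ of independent variables changes by at most $d_l$ when the $l$-th variable is changed, then
\[
\mathbb P(|Z-\mathbb EZ|>x)\leq2\exp\big(-2x^2/\textstyle\sum d_l^2\big).
\]
Let $M_m^*$ be defined as $M_m$, with $t(a_i,a_j)$ in place of $t_{ij}$. The trace of $(M_m^*)^4$ is $k^{-4}$ times a sum of unit complex numbers over closed walks of length four. It changes by at most $8/k$ when one $a_i$ is changed, and its expectation is at most $\eta_m+O(1/k)$. Since $n\exp(-\sqrt k/C)\to0$, with probability $1-o(1)$ we have
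\begin{equation}\label{trace}
\tr(M_m^*)^4\leq\eta_m+2k^{-1/4}\quad\hbox{for all }|m|\leq n/2 .
\end{equation}
By Fubini's theorem we can fix $a_1^0,\dots,a_k^0$ satisfying (a)--(d) and such that (\ref{trace}) has conditional probability at least $1/2$. Only the $\xi_i$ and $U_{ij}$ remain random.

{\em Step 2: the numbers $\e_{ij}$.} Let $\Pi_j$ be the orthogonal projection of $\c^2$ onto $\c a_j^0$. Then $\nu^0_{ij}p^0_{ij}=-\I\,\Pi_ja_i^0$. Consider $Y=\{v\in\r^k\,/\,\sum v_j\Pi_j=0\}$. By (c), the averaged Gram operator of the $\Pi_j$, on the four-dimensional space of Hermitian matrices, converges to a positive definite one. Hence the orthogonal projection of $\r^k$ onto $Y^\perp$ has entries $O(1/k)$. So on the space $\Lambda^2Y$ of antisymmetric matrices with rows in $Y$, each functional $w\mapsto w_{ij}$, $i\neq j$, has norm $1-O(1/k)$. A standard Gaussian element of $\Lambda^2Y$ therefore satisfies $k^{-3}\leq|w_{ij}|\leq k$ for all $i\neq j$ with positive probability. We fix such a $w$ and set $\e_{ij}=\e\,w_{ij}\nu_{ij}^0$. Then
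\begin{equation}\label{balance}
\sum_j\e_{ij}p_{ij}^0=-\I\e\sum_jw_{ij}\Pi_ja_i^0=0 .
\end{equation}

{\em Step 3: the angles.} Define $c^0_{ij}$ as $c_{ij}$, with the points $p^0$ in place of $q$, and let
\[
\sigma^0_{ij}=\e_{ij}\log|\e_{ij}|-\e_{ij}+c^0_{ij}-c^0_{ji}.
\]
This is antisymmetric and $|\sigma_{ij}^0|\lesssim\e$. For $i<j$, round $t(a_i,a_j)+\sigma^0_{ij}/\nu^0_{ij}$ to the nearest point of $\frac\pi n\z$ and add $\pi U_{ij}/n$. This defines $t_{ij}$, and we put $t_{ji}=\pi-t_{ij}$. For all $i\neq j$,
\[
t_{ij}=t(a_i,a_j)+\sigma^0_{ij}/\nu^0_{ij}+O(\e^{6/5}).
\]
Since $\sin\sigma_{ij}=\nu(a_i,a_j)\sin(t_{ij}-t(a_i,a_j))$, we get (1) and $|\sigma_{ij}-\sigma^0_{ij}|\lesssim\e^{6/5}$. Moreover $|q_{ij}-p^0_{ij}|\lesssim\e^{2/3}$, so $|c_{ij}-c^0_{ij}|\lesssim\e^{5/3}$. Together with (a)--(c) and (\ref{balance}), this proves (2), (3) and (4), for all values of $\xi_i$ and $U_{ij}$.

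{\em Step 4: the matrices.} We have $\|M_m\|^4\leq\tr M_m^4$. If $|m|\leq\e^{-3/4}$, then $|\tr M_m^4-\tr(M_m^*)^4|\lesssim\e^{1/4}$, and we use (\ref{trace}). For larger $|m|$ we estimate the expectation of the term
\[
\exp\big(2\I m(t_{i_1i_2}+t_{i_2i_3}+t_{i_3i_4}+t_{i_4i_1})\big),
\]
for distinct indices at which $|\nabla\Theta|\geq1/k$.

Suppose that $\e^{-3/4}<|m|\leq\e^{-5/4}$. The sum of the four angles is a quantity independent of $\xi$, plus $\e^{2/3}d\Theta(\xi)$, plus an error $\lesssim\e^{4/3}$. After multiplication by $m$ the error is $\lesssim\e^{1/12}$. Also
\[
|\mathbb E\exp(2\I m\e^{2/3}d\Theta(\xi))|\leq\frac{Ck}{|m|\e^{2/3}}\lesssim\e^{1/12}.
\]
Suppose instead that $\e^{-5/4}<|m|\leq n/2$. Averaging only over the variable $U$ of the edge $\{i_1,i_2\}$ gives the bound $n/(2|m|n')\leq\e^{1/20}$.

By (d), $\mathbb E\tr M_m^4=o(1)$ uniformly in both ranges. This trace changes by $O(1/k)$ when one $\xi_i$ is changed, and by $O(1/k^2)$ when one $U_{ij}$ is changed. By McDiarmid's inequality, with probability $1-o(1)$ it is within $k^{-1/4}$ of its expectation for all $|m|\leq n/2$. Any outcome for which this and (\ref{trace}) hold satisfies (5).
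\end{proof}

\section{Non-orientable surfaces}

\begin{theorem}\label{Th:nonor}
For every sufficiently large integer $k$ there is a Hamiltonian stable minimal Lagrangian immersion in $\s^2\times\s^2$ of a compact connected non-orientable surface of Euler characteristic
\[
\chi=-2k(k-2)\lceil\exp(2k^{1/4})\rceil .
\]
Its first eigenspace has dimension six and consists of the coordinate functions. As $k\to\infty$ the images converge to $\s^2\times\s^2$ in the Hausdorff distance.
\end{theorem}

We fix configurations as in Proposition \ref{Prop:conf}. Multiplication by $e^{\I\pi/n}$ generates a group $\Gamma\cong\z_n$ acting on $W$, because $-1=\tau^2$.

\subsection{The approximate solution}
On $S_{a_i}$ minus the {\em punctures} $\pm q_{ij}$ we consider the odd function
\[
u_i=\sum_{j\neq i}\e_{ij}\,G(\langle\cdot,q_{ij}\rangle).
\]
By (\ref{Green}) and the balancing condition, $(\Delta+2)u_i$ is a linear function of size $\lesssim\e^{5/3}$. We define a Legendrian immersion $X_i$ by normalizing the two orthogonal vectors
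\begin{equation}\label{graph}
\tilde\Psi=a_i-u_i\,p-\nabla u_i,\qquad\tilde N=p+u_i\,a_i,\qquad p\in S_{a_i}.
\end{equation}
It is Legendrian because $d\tilde\Psi=-(\nabla^2u_i+u_i\,\mathrm{Id})\,dp$ is orthogonal to $a_i$ and $p$. Since $u_i$ is odd, the involution $\iota(\Psi,N)=(\Psi,-N)$, which acts on $W$, satisfies $\iota X_i(p)=X_i(-p)$. We shall join the $nk$ surfaces $\gamma X_i$, $\gamma\in\Gamma$, at their punctures.

Fix $i<j$ and write $a=a_i$, $q=q_{ij}$, $\sigma=\sigma_{ij}$, $e=\e_{ij}$ and $R=\sqrt{|e|}$. Near $(a,q)\in V$ we use the coordinates
\[
\tilde\Psi=a+vq+x,\qquad\tilde N=q+sa+y,\qquad s+v+\langle x,y\rangle=0,
\]
where $x,y\in\{a,q\}^\perp$. The Legendrian condition is $ds+\langle x,dy\rangle=0$, or equivalently $dv+\langle y,dx\rangle=0$. So any function $s(y)$ defines a Legendrian surface, with $x=-\nabla s$. So does any function $v(x)$, with $y=-\nabla v$. We denote by $\tilde O(g)$ a function of $y$ whose derivatives satisfy $|y|^l|D^l\cdot|\lesssim g$ for $0\leq l\leq8$, and likewise for functions of $x$.

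For $|y|\leq k^{-3}$, the surface $X_i$ is given by
\begin{equation}\label{side1}
s=\sqrt{1+|y|^2}\;u_i\bigg(\frac{q+y}{\sqrt{1+|y|^2}}\bigg)=e\log|y|+c_{ij}+\tilde O(\e|y|).
\end{equation}

Next consider $\tau^{-1}e^{\I t_{ij}}X_j$, which is the same surface of $W$ as $e^{\I t_{ij}}X_j$. Put $b=e^{\I t_{ij}}a_j=\sin\sigma\,a+\cos\sigma\,q$ and $b'=\cos\sigma\,a-\sin\sigma\,q$. From $t_{ji}=\pi-t_{ij}$ we get $e^{\I t_{ij}}q_{ji}=-b'$. Using (\ref{side1}) for $(j,i)$ and $\e_{ji}=-e$, near the puncture $q_{ji}$ the first component of this surface is proportional to
\[
b'+x'+v'b,\qquad v'=e\log|x'|-c_{ji}+\tilde O(\e|x'|).
\]
In our coordinates $x=x'/(\cos\sigma+v'\sin\sigma)$ and $v=(v'\cos\sigma-\sin\sigma)/(\cos\sigma+v'\sin\sigma)$. Hence for $R\leq|x|\leq4R$ it is given by
\begin{equation}\label{side2}
v=e\log|x|-c_{ji}-\sigma+\tilde O(\e^{3/2}).
\end{equation}

The model neck is $s=e\log|y|+c_{ij}$. On it $x=-ey/|y|^2$, which is the equation of the Lagrangian catenoid, and $|x||y|=R^2$. It is also given by
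\begin{equation}\label{model}
v=e\log|x|-e\log|e|+e-c_{ij}.
\end{equation}
On $2R\leq|y|\leq3R$ the model differs from (\ref{side1}) by $\tilde O(\e^{3/2})$. On $2R\leq|x|\leq3R$, the matching condition says that (\ref{model}) differs from (\ref{side2}) by $\tilde O(\e^{6/5})$. We use the model where $|x|,|y|\leq2R$. On these two annuli we interpolate the functions $s$ and $v$, respectively, with a fixed cut-off function of $|y|/R$ or $|x|/R$. This joins the puncture $q_{ij}$ of $X_i$ to the puncture $q_{ji}$ of $e^{\I t_{ij}}X_j$. The image of this neck by $\iota$ joins the two opposite punctures.

We do this for all $i<j$ and translate by $\Gamma$. Each puncture is used exactly once, and we obtain a $\Gamma$-equivariant Legendrian immersion
\[
X_0:\Sigma\to W,\qquad\Phi_0=\pi\circ X_0,
\]
of a compact surface made of $nk$ spheres and $nk(k-1)$ necks. Thus
\begin{equation}\label{chi}
\chi(\Sigma)=-2nk(k-2).
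\end{equation}
Let $h_0$ be the induced metric and $\theta_0$ the angle. Let $\Sigma_i$ be the piece formed by $X_i$ and the adjacent halves of the necks, cut along $|x|=|y|$. The union $D=\bigcup_i\Sigma_i$ is a fundamental domain for $\Gamma$.

We choose a smooth $\Gamma$-invariant weight $\rho$, with $|\nabla^l\rho|\leq C\rho^{1-l}$ for $l\leq6$. In the necks it is comparable to $\max(|x|,|y|)$, and on the spheres to the minimum of $k^{-3}$ and the distance to the punctures. Then $\e\lesssim\rho^2$. The H\"older norms $\|\cdot\|_{l+1/2}$ of $C^{l,1/2}$ are taken in the metric $\rho^{-2}h_0$.

\begin{lemma}\label{Lem:geom}
\begin{enumerate}
\item After rescaling by $\rho^{-1}$ about any point, $h_0$ and $\Phi_0$ have uniformly bounded geometry up to order six. In the metric $\rho^{-2}h_0$, the necks $\{|x|,|y|\leq k^{-3}\}$ are uniformly equivalent to flat cylinders of radius one and length at most $C|\log\e|$. At distance at least $\e^{1/3}$ from the punctures, $h_0$ is the round metric up to a factor $1+o(1)$.
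\item $\int_D\rho^{-2}\lesssim1$, and $\int_{\Sigma_i}\rho^{-2}|F|^2\lesssim\int_{\Sigma_i}(|\nabla F|^2+|F|^2)$ for every $F$.
\item $\int_D(c+\mu_A)^2$ is uniformly comparable to $k(c^2+|A|^2)$, and $\int_D|\nabla\mu_A|^2$ to $k|A|^2$, for $c\in\r$ and $A\in\mathfrak{so}(4)$.
\item The angle has a small real determination, with $\|\rho^2\theta_0\|_{1/2}\lesssim\e^{6/5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The model neck is the dilation by $R$ of the fixed surface $x=\mp y/|y|^2$. The errors in (\ref{side1}), in (\ref{side2}) and in the interpolation are $o(1)$ after division by $\rho^2$, together with their scaled derivatives. In the necks $h_0$ is uniformly equivalent to $|dx|^2+|dy|^2$. On the spheres $|u_i|+\rho|\nabla u_i|+\rho^2|\nabla^2u_i|\lesssim\e$, and similarly for higher derivatives. This gives (1).

On a cylinder of length $\ell\geq1$, the integral of $|F|^2$ is at most $C\ell$ times its integral over the first unit segment, plus $C\ell^2\int|\nabla F|^2$. We apply this from the end of each half neck where $\rho$ is comparable to $k^{-3}$, and get (2).

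On $\{a\}\times S_a$ we have $\mu_A=-\langle\cdot,Aa\rangle$. So (3) follows from (1) and the equidistribution of the $a_i$.

To prove (4) we use (\ref{angle}), noting that $1-\det S\geq1-(\tr S)^2/4$. For the surface (\ref{graph}), the shape operator of $N$ is, up to sign,
\[
\big(\mathrm{Id}+O(u_i^2+|\nabla u_i|^2)\big)(\nabla^2u_i+u_i\,\mathrm{Id}).
\]
Hence $\rho^2|\tr S|\lesssim\e^{5/3}+\e^3\rho^{-2}\lesssim\e^{5/3}$. Where the surface is given by $s(y)$ with $R/2\leq|y|\leq3R$, the shape operator is $(\mathrm{Id}+O(|y|^2+s^2+|\nabla s|^2))\nabla^2s$. Since $\log|y|$ is harmonic, $\rho^2|\tr S|\lesssim\e^{3/2}$ there. On the annulus $2R\leq|x|\leq3R$ the same computation with $v(x)$ gives $\rho^2|\tr S|\lesssim\e^{6/5}$. These bounds persist after one scaled derivative.
\end{proof}

\subsection{The spectrum}
We regard the elements of $\mathcal K$ as functions on $\Sigma$ by composing with $X_0$.

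\begin{proposition}\label{Prop:gap}
For large $k$, every function $F$ on $(\Sigma,h_0)$ which is $L^2$-orthogonal to $\mathcal K$ satisfies $\int_\Sigma|\nabla F|^2\geq3\int_\Sigma|F|^2$.
\end{proposition}
\begin{proof}
Suppose that this fails for a sequence of values of $k$. We complexify and decompose under $\Gamma$, which preserves $\mathcal K$. We obtain functions $F\perp\mathcal K$ and integers $m=m_k$, $|m|\leq n/2$, such that
\[
F\circ e^{\I t}=e^{2\I mt}F\quad\Big(t\in\frac\pi n\z\Big),\qquad\frac1k\int_D|F|^2=1,\qquad\frac1k\int_D|\nabla F|^2\leq3 .
\]
After passing to a subsequence, either $|m|\to\infty$ or $m$ is constant.

{\em Step 1: passing to the spheres.} Around each puncture there are at least $k^{1/4}/C$ disjoint dyadic annuli with radii between $\e^{1/3}$ and $\e^{1/4}$. Choose the one on which $F$ has least energy. On it, interpolate between $F$ and its mean value, and extend by this constant over the inner disc. We get functions $F_i$ on $S_{a_i}$. By the Poincar\'e inequality, each modification adds at most $Ck^{-1/4}$ times the energy of $F$ in that family of annuli. By Lemma \ref{Lem:geom}(2), the integral of $|F|^2$ over $D\cap\{\rho\leq C\e^{1/4}\}$ is $\lesssim\e^{1/2}$. Hence
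\begin{equation}\label{norms}
\frac1k\sum_i\|F_i\|^2\to1,\qquad\limsup\frac1k\sum_i\|\nabla F_i\|^2\leq3,
\end{equation}
where $\|\cdot\|$ is the $L^2$-norm of the unit sphere.

For a function $g$ on $S_{a_i}$, let $\bar g(p)$ be its mean over the disc $B(p)$ of centre $p$ and radius $k^{-1/4}$. Comparing means on consecutive dyadic annuli and using the Cauchy-Schwarz inequality,
\[
|\bar F_i(\pm q_{ij})-F_i(\pm q_{ij})|^2\leq C|\log\e|\int_{B(\pm q_{ij})}|\nabla F_i|^2 .
\]
In the same way, $|F_i(\pm q_{ij})-e^{2\I mt_{ij}}F_j(\pm q_{ji})|^2$ is at most $C|\log\e|$ times the energy of $F$ in the corresponding neck. The necks are disjoint, and each point lies in at most $C\sqrt k$ of the discs. Therefore
\begin{equation}\label{jump}
\frac1{k^2}\sum_{i\neq j,\,\pm}|\bar F_i(\pm q_{ij})-e^{2\I mt_{ij}}\bar F_j(\pm q_{ji})|^2\leq C\,\frac{|\log\e|}{\sqrt k}\to0 .
\end{equation}
The same bound on the overlaps gives, for every $g$,
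\begin{equation}\label{sample}
\frac1k\sum_{j,\,\pm}|\bar g(\pm q_{ij})|^2\leq C\|g\|^2 .
\end{equation}

{\em Step 2: truncation.} We identify each $S_a$ with the sphere $\s^2$ of unit imaginary quaternions by $p=\omega a$, so that $V=\s^3\times\s^2$. We give $\s^3$ its uniform probability. Write $p(a,b)=\omega(a,b)a$, and note that $\omega(a,b)=\omega(1,ba^{-1})$. By (\ref{density}),
\[
\beta(g):=\int_{\s^3}\sum_\pm|g(\pm\omega(a,b))|^2\,db=\frac1\pi\int_{\s^2}|\langle\I,\omega\rangle|\,|g|^2\,d\omega .
\]
Since $\beta(g)=0$ only for $g=0$, Rellich's theorem gives, for each $\delta>0$, a constant $C_\delta$ such that
\begin{equation}\label{Ehrling}
\|g\|^2\leq\delta\|\nabla g\|^2+C_\delta\,\beta(g).
\end{equation}

Fix an integer $L\geq1$. Let $f_i$ be the projection of $F_i$ on the space $\mathcal H_L$ of spherical harmonics of degree at most $L$. Then $\|F_i-f_i\|^2\leq L^{-2}\|\nabla F_i\|^2$. We apply (\ref{sample}) to $F_i-f_i$. As $\mathcal H_L$ has finite dimension,
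\[
\bar f_i(\pm q_{ij})=f_i(\pm\omega(a_i,a_j))+o(1)\|f_i\|.
\]
So (\ref{jump}) yields, with $C$ independent of $L$,
\[
\limsup\frac1{k^2}\sum_{i\neq j,\,\pm}|f_i(\pm\omega(a_i,a_j))-e^{2\I mt_{ij}}f_j(\pm\omega(a_j,a_i))|^2\leq\frac C{L^2}.
\]
We expand the square. The measures $\frac1k\sum_j\delta_{a_ja_i^{-1}}$ tend to the uniform one, uniformly in $i$, by Proposition \ref{Prop:conf}(4) and the compactness of $\s^3$. Since $\omega$ is continuous almost everywhere, we obtain
\begin{equation}\label{key}
\limsup\Big(\frac1k\sum_i\beta(f_i)-\Re\,T_k\Big)\leq\frac C{L^2},
\end{equation}
where $\Re$ denotes the real part and
\[
T_k=\frac1{k^2}\sum_{i\neq j}e^{-2\I mt_{ij}}K_{a_i,a_j}(f_i,f_j),\qquad
K_{a,b}(g,g')=\sum_\pm g(\pm\omega(a,b))\,\overline{g'(\pm\omega(b,a))} .
\]
In a basis of $\mathcal H_L$, the kernel $K$ is a bounded matrix function on $\s^3\times\s^3$, continuous outside a closed null set. We can approximate it in $L^2$ by a kernel $K'$ whose entries are finite sums of products of a continuous function of $a$ and a continuous function of $b$. By equidistribution and the Cauchy-Schwarz inequality, replacing $K$ by $K'$ changes $T_k$ by at most $\|K-K'\|_{L^2}+o(1)$.

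{\em Step 3: the case $|m|\to\infty$.} With $K'$ in place of $K$, the sum $T_k$ is bounded by a constant, depending on $K'$, times $\|M_{-m}\|$. So $T_k\to0$ by Proposition \ref{Prop:conf}(5). Now (\ref{norms}), (\ref{Ehrling}) and (\ref{key}) give
\[
1\leq3\delta+(3+CC_\delta)L^{-2}.
\]
This is false if we choose first $\delta$ small and then $L$ large.

{\em Step 4: the case of constant $m$.} Passing to a subsequence, there is $F_\infty\in L^2(V)$ such that
\[
\frac1k\sum_i\int_{\s^2}F_i\,\varphi(a_i,\cdot)\to\int_VF_\infty\,\varphi\quad\hbox{for all continuous }\varphi .
\]
By lower semicontinuity, $\int_V|\nabla_NF_\infty|^2\leq3$. Let $f(a)$ be the projection of $F_\infty(a,\cdot)$ on $\mathcal H_L$. Along a further subsequence, for every Hermitian form $\phi$ on $\mathcal H_L$ the defect
\[
d(\phi)=\lim\frac1k\sum_i\phi(f_i)-\int_{\s^3}\phi(f(a))\,da
\]
exists. It is linear in $\phi$, and it is non-negative when $\phi\geq0$, again by lower semicontinuity.

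We have $t_{ij}=t(a_i,a_j)+o(1)$. Approximating the kernel $e^{-2\I mt(a,b)}K_{a,b}$ as in Step 2, we see that $T_k$ converges to the corresponding double integral of $f$. So (\ref{key}) becomes
\begin{equation}\label{defect}
d(\beta)+\tfrac12\mathcal D(f)\leq CL^{-2},
\end{equation}
where
\[
\mathcal D(f)=\iint\sum_\pm\big|f(a,\pm\omega(a,b))-e^{2\I mt(a,b)}f(b,\pm\omega(b,a))\big|^2\,da\,db .
\]
By (\ref{Ehrling}) and (\ref{defect}), $d(\|\cdot\|^2)\leq3\delta+CC_\delta L^{-2}$. Hence
\[
\int_V|F_\infty|^2\geq1-3\delta-(3+CC_\delta)L^{-2}.
\]
Letting $L\to\infty$ and then $\delta\to0$, we get $\int_V|F_\infty|^2\geq1$.

By (\ref{density}), $\mathcal D$ is continuous on $L^2(V)$, so (\ref{defect}) also gives $\mathcal D(F_\infty)=0$. In view of (\ref{meet}) and (\ref{density}), this means that
\[
F_\infty(X)=e^{2\I mt}F_\infty(e^{-\I t}\tau X)\quad\hbox{for almost all }(X,t).
\]
(For the lower sign in $\mathcal D$, replace $t$ by $t+\pi$.) By continuity of the circle action on $L^2(V)$, the identity holds for every $t$. Thus $F_\infty\circ\tau=F_\infty$ and $F_\infty\circ e^{\I t}=e^{2\I mt}F_\infty$.

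Finally, $\mathcal K\otimes\c$ is spanned by functions $\varphi$ with $\varphi\circ e^{\I t}=e^{2\I m't}\varphi$, where $m'\in\{0,\pm1\}$. If $m'\neq m$, then $\varphi\perp F_\infty$ by equivariance. If $m'=m$, then $\int_DF\bar\varphi=\frac1n\int_\Sigma F\bar\varphi=0$, and $\varphi\perp F_\infty$ in the limit. Proposition \ref{Prop:limit} now gives $4\leq\int_V|\nabla_NF_\infty|^2\leq3$, a contradiction.
\end{proof}

The $\Gamma$-invariant part of $\mathcal K$ is spanned by $1$ and the $\mu_A$ with $A\in\mathfrak u(2)$.

\begin{lemma}\label{Lem:linear}
There is a linear map which assigns to each $\Gamma$-invariant $\varphi\in C^{0,1/2}(\Sigma)$ a $\Gamma$-invariant function $\mathcal G\varphi$ and an element $A\in\mathfrak u(2)$ such that
\[
(\Delta+2)\,\mathcal G\varphi=\varphi+\mu_A,\qquad\|\mathcal G\varphi\|_{5/2}+|A|\lesssim\|\rho^2\varphi\|_{1/2}.
\]
\end{lemma}
\begin{proof}
All integrals are over $\Sigma/\Gamma$. By Proposition \ref{Prop:gap}, $Q(f)\geq\frac14\|f\|^2_{H^1}$ for invariant functions $f$ orthogonal to $\mathcal K$. By Lemma \ref{Lem:geom}(2), $|\int\varphi f|\lesssim\|\rho^2\varphi\|_{1/2}\|f\|_{H^1}$ for all invariant $f$. The Lax-Milgram theorem gives an invariant $f_1\perp\mathcal K$ with
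\[
(\Delta+2)f_1=\varphi+c+\mu_A,\qquad\|f_1\|_{H^1}\lesssim\|\rho^2\varphi\|_{1/2},
\]
for some $c\in\r$ and $A\in\mathfrak u(2)$. Testing the equation against $c+\mu_A$ and using Lemma \ref{Lem:geom}(3), we get the same bound for $|c|+|A|$. Put $\mathcal G\varphi=f_1-c/2$. By Lemma \ref{Lem:geom}(2), its $L^2$-norm in the metric $\rho^{-2}h_0$ also satisfies this bound. We multiply the equation by $\rho^2$ and apply the interior Schauder estimates in that metric, whose constants are uniform by Lemma \ref{Lem:geom}(1).
\end{proof}

\subsection{Proof of Theorem \ref{Th:nonor}}
We first describe the Legendrian deformations of $X_0$. For $z\in\s^2\times\s^2$, let $\kappa_z$ be the product of the inverses of the two Lambert equal-area projections centred at $z$. It maps a ball of fixed radius in the tangent space symplectically onto a neighbourhood of $z$. Its differential at $0$ is the identity, and it is equivariant under $\mathrm{SO}(4)$.

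For $x\in\Sigma$ and small $\zeta\in T_x\Sigma$, let $E(x,\zeta)\in W$ be the endpoint of the horizontal lift, starting at $X_0(x)$, of the path
\[
s\mapsto\kappa_{\Phi_0(x)}(s\,Jd\Phi_0(\zeta)),\qquad0\leq s\leq1 .
\]
For fixed $x$ these paths fill a Lagrangian disc, so $E(x,\cdot)$ is Legendrian. Hence $E^*\alpha$ vanishes on the fibres of $T\Sigma$, and it is given by covectors $\lambda(x,\zeta)\in T_x^*\Sigma$. They are obtained by integrating the K\"ahler form along the paths, and $\lambda(x,\zeta)=-\langle\zeta,\cdot\rangle+O(|\zeta|^2/\rho)$. By Lemma \ref{Lem:geom}(1), the map $\lambda(x,\cdot)$ is invertible for $|\zeta|\leq\rho(x)/C$, with uniform bounds after rescaling.

For a function $f$ with $\|f\|_{5/2}\leq\min\rho^2/C$, we define $\zeta_f$ by $\lambda(x,\zeta_f(x))=-df_x$, and put
\[
X_f(x)=R_{f(x)}E(x,\zeta_f(x)).
\]
Then $X_f^*\alpha=df+\lambda(\cdot,\zeta_f)=0$. So $X_f$ is a Legendrian immersion, and it is equivariant if $f$ is invariant.

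Let $\theta(f)$ be its angle. The rotation $R_f$ contributes exactly $2f$. The rest is a smooth function of $(x,\nabla f,\nabla^2f)$. To first order, $\pi\circ X_f$ is the normal variation $J\nabla f$. Since $\Omega$ is parallel along horizontal curves, this variation changes the angle by $\hbox{div}\,\nabla f$. Therefore
\[
\theta(f)=\theta_0+\Delta f+2f+\mathcal N(f),
\]
where $\mathcal N$ vanishes to second order at $0$. Near a point $x$, rescale the base by $\rho(x)^{-1}$ and replace $f$ by $f/\rho(x)^2$. Then $\theta(f)-2f$ becomes a function of the position and of the first two derivatives of the rescaled $f$, with uniformly bounded derivatives up to order three, by Lemma \ref{Lem:geom}(1). Taylor's formula and $\e\lesssim\rho^2$ give
\begin{equation}\label{quad}
\|\rho^2(\mathcal N(f)-\mathcal N(f'))\|_{1/2}\lesssim\e^{-1}(\|f\|_{5/2}+\|f'\|_{5/2})\,\|f-f'\|_{5/2}.
\end{equation}

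Consider the map $f\mapsto-\mathcal G(\theta_0+\mathcal N(f))$ on the invariant functions with $\|f\|_{5/2}\leq\e^{9/8}$. By Lemmas \ref{Lem:geom}(4) and \ref{Lem:linear} and by (\ref{quad}), its values have norm $\lesssim\e^{6/5}+\e^{5/4}$, and its Lipschitz constant is $\lesssim\e^{1/8}$. For large $k$ it is a contraction of this ball. Its fixed point satisfies
\[
\theta(f)=\mu_A\circ X_0\quad\hbox{for some }A\in\mathfrak u(2),
\]
and it is smooth by elliptic regularity. Put $\Phi=\pi\circ X_f$. As $\|f\|_{5/2}/\rho^2\lesssim\e^{1/8}$, the differentials of $\Phi$ and $\Phi_0$, seen as maps into $\r^6$, differ by $o(1)$ uniformly. In particular the metric $h$ induced by $\Phi$ satisfies $(1-o(1))h_0\leq h\leq(1+o(1))h_0$.

We show that $A=0$. The flow of the Killing field defined by $A$ preserves the area of $\Phi$, and the normal part of this field is $\pm J\nabla(\mu_A\circ X_f)$. The first variation formula gives
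\[
0=\int_D\langle\nabla\theta(f),\nabla(\mu_A\circ X_f)\rangle_h\,dv_h=\int_D|\nabla(\mu_A\circ X_0)|^2\,dv_{h_0}+o(1)\,k|A|^2 .
\]
So $A=0$ by Lemma \ref{Lem:geom}(3). Thus $\theta(f)=0$, and $\Phi$ is a minimal Lagrangian immersion.

Let $0=\lambda_0\leq\lambda_1\leq\cdots$ denote the eigenvalues. Since $\dim\mathcal K=7$, Proposition \ref{Prop:gap} gives $\lambda_7(h_0)\geq3$. By the min-max principle, $\lambda_7(h)\geq3-o(1)>2$. On the other hand, the functions $\mu_B\circ X_f$, $B\in\mathfrak{so}(4)$, are eigenfunctions of $h$ with eigenvalue $2$. They form a six-dimensional space by Lemma \ref{Lem:geom}(3). Consequently
\[
0=\lambda_0(h)<\lambda_1(h)=\dots=\lambda_6(h)=2<\lambda_7(h).
\]
So $\Sigma$ is connected, $\Phi$ is Hamiltonian stable, and the first eigenspace is as stated. The Euler characteristic is given by (\ref{chi}). It is negative, so $\Sigma$ is non-orientable by Theorem \ref{Th:or}.

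Finally, $\Phi(\Sigma)$ passes within distance $o(1)$ of every oriented plane which contains one of the points $a_i$. These points become dense in $\s^3$, and so the images become dense in $\s^2\times\s^2$. \qed

\end{document}
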